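\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.} }

\begin{document}

\title{Compactness and Existence for Poincar\'e--Einstein Metrics on the 5-Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem at infinity for Einstein metrics on the 5-ball on an explicit, non-perturbative set of boundary data. A conformal class on $S^4$ is a conformal infinity whenever it can be joined to the round class through classes with Yamabe constant above $10\sqrt3\,\pi$. In particular, every closed convex hypersurface in $\R^5$ whose principal curvatures have pointwise ratio at most $3.7$ is a conformal infinity. The proof rests on a compactness theorem which assumes nothing about the curvature of the filling.
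\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction.}

Let $B$ be the open 5-ball and $\rho$ a defining function for $\partial B=S^4$. A metric $g$ on $B$ is {\it Poincar\'e--Einstein} if
\begin{equation}
\Ric_g=-4g
\end{equation}
and $\rho^2g$ extends to a $C^2$ metric on $\bar B$. The conformal class induced on $S^4$ is the {\it conformal infinity} of $g$. The existence problem asks which classes arise in this way.

Graham and Lee [14] filled all classes near the round one, in every dimension, and Biquard [4] and Lee [21] extended this to perturbations of other non-degenerate metrics. For the 4-ball there is now a global answer. Following the degree-theoretic program of Anderson [2] and the work of Chang and Ge [6], every class of positive Yamabe type on $S^3$ has been shown to have a filling; see Mazurowski, Wang, Yao and Zhou [24] and Loren [23]. That statement cannot hold in all dimensions, since Gursky and Han [16] found positive classes on $S^7$ with no filling on the ball.

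Above dimension four, the existence theorems known to us are perturbative, or use gluing or symmetry. The compactness theorem of Chang, Ge, Jin and Qing [7] requires closeness to the hyperbolic case, measured by a constant which is not explicit. The difficulty is Ricci-flat bubbling. In dimension four it is excluded by the topology of the ball. In dimension five it is not: B\"ohm's Ricci-flat metric [5] lives on $\R^3\times S^2$, which embeds in $B$.

We prove a global existence theorem in dimension five. Write $Y[\gamma]=\inf\int R\,dv/\vol^{1/2}$ for the Yamabe constant, so that the round $S^4$ has $Y=8\sqrt6\,\pi$.

\begin{theorem}\label{main}
Let $[\gamma]$ be a smooth conformal class on $S^4$ which can be joined to the round class by a path of classes with
\begin{equation}\label{thr}
Y>10\sqrt3\,\pi .
\end{equation}
Then $[\gamma]$ is the conformal infinity of a Poincar\'e--Einstein metric on the 5-ball.
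\end{theorem}

The hypothesis is easily checked on large families. Below, the Weyl tensor is normed as an endomorphism of $\Lambda^2$.

\begin{corollary}\label{cor}
Each of the following is the conformal infinity of a Poincar\'e--Einstein metric on the 5-ball.

(i) Any class joined to the round class by a path on which $\int|W|^2<\frac72\pi^2$.

(ii) Any smooth closed hypersurface in $\R^5$ with positive principal curvatures and $\int|W|^2<\frac72\pi^2$. This includes all those with $\kappa_{\max}\le3.7\,\kappa_{\min}$ at every point, and so all ellipsoids with axis ratio at most $1.9$.
\end{corollary}

The constant in \eqref{thr} comes from a volume gap. Let $\theta_*$ be the supremum of $\vol N/\vol S^4$ over closed connected oriented 4-manifolds $N$ with $\Ric=3g$ and signature zero, other than the unit sphere. The product $S^2\times S^2$ gives $\theta_*\ge2/3$. We show that $\theta_*<25/32$, and we prove Theorem \ref{main} with \eqref{thr} replaced by the weaker condition
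\begin{equation}\label{thr2}
Y>0,\qquad Y^2>384\pi^2\,\theta_* .
\end{equation}
The method therefore cannot go below $Y=16\pi$. We do not prove that it reaches this value, and we make no claim about uniqueness.

The paper is arranged as follows. After preliminaries in \S1, the gap is proved in \S2, using the matrix potential which Yan [26] recently introduced for Ricci-flat ALE spaces. In \S3 we study the boundary values of distance functions. These were first related to the Yamabe constant by Dutta and Javaheri [13] and Li, Qing and Shi [22], and they were combined with the Euclidean Sobolev inequality in [6], [24]. We obtain their differential inequality from the focal point comparison behind Anderson's width estimate [1, Prop.~5.1]. In \S4 these functions are used to build a harmonic gauge on a collar of uniform size, which gives compactness (Theorem \ref{cpt}). Existence follows in \S5 from a parity argument of the kind used by Dancer [12] in analytic bifurcation theory.

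\section{Conformally Compact Metrics on the Ball.}

Fix a path of classes satisfying \eqref{thr2} and starting at the round class. Using first eigenfunctions of the conformal Laplacian, represent it by a path $\gamma_t$, $t\in[0,1]$, of metrics of positive scalar curvature, with $\gamma_0$ the unit sphere. The Yamabe constant is continuous in the $C^2$ topology. After approximation by Bernstein polynomials, which preserves the endpoints, we may thus assume that $\gamma_t$ is polynomial in $t$. For some constant $\theta_1$,
\begin{equation}\label{th1}
Y[\gamma_t]^2\ge384\pi^2\theta_1,\qquad \theta_1>\theta_*\ge 2/3 .
\end{equation}

Identify $B$ with $\R^5$, with polar coordinates $(r,y)$, and take $\rho=2e^{-r}$ for $r\ge1$. Let $P_s$ be the Schouten tensor of $\gamma_s$. Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Define model metrics
\[
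b_t=dr^2+\sinh^2 r\,\gamma_s+\tfrac12\gamma_s-P_s,\qquad s=t\chi(r/\Lambda).
\]
Then $b_0$ is hyperbolic. Fix $\Lambda$ so large that all sectional curvatures of all the $b_t$ are within $1/100$ of $-1$. Near infinity,
\[
\rho^2b_t=d\rho^2+\gamma_t-\rho^2P_t+\tfrac1{16}\rho^4\gamma_t .
\]
This agrees with the Fefferman--Graham expansion below order four, so
\begin{equation}\label{err}
|\nabla^j(\Ric_{b_t}+4b_t)|=O(\rho^4)\quad\text{for all }j .
\end{equation}

Let $C^{k,\alpha}_\mu=\rho^\mu C^{k,\alpha}(B,b_0)$ be the usual weighted H\"older spaces, and let $C^\infty_\mu$ be their intersection. Put $\delta=5/2$ and
\[
\X_t=\{g:\ \Ric_g=-4g,\ \ g-b_t\in C^\infty_\delta\}.
\]
If $g\in\X_t$, then $\rho^2g\in C^{2,1/2}(\bar B)$ and $g$ has conformal infinity $[\gamma_t]$. The goal is to show that $\X_1\ne\emptyset$. Throughout, $\Delta=\tr\nabla^2$. Note that $\Delta_g\rho^a=(a(a-4)+o(1))\rho^a$ at infinity.

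We use the standard inequality for the distance $w$ between two maps $F,F':(B,g)\to(B,b_t)$, cf.~[25]. With $\tau$ the tension field, one has weakly
\begin{equation}\label{SY}
\Delta w\ge-|\tau(F)|-|\tau(F')|+{\bf 1}_O\min(w,1),
\end{equation}
where $O$ is any open set on which the singular values of $dF'$ are at least $9/10$. This follows from the Hessian comparison $\nabla^2d\ge k\tanh(kd/2)(|v_1^\perp|^2+|v_2^\perp|^2)$ on the product of two copies of a Hadamard manifold of curvature at most $-k^2$.

A map $F:B\to B$ has {\it bounded displacement} if $d_{b_t}(F(p),p)$ is bounded.

\begin{lemma}\label{asy}
Let $g\in\X_t$. Suppose $F:(B,g)\to(B,b_t)$ has bounded displacement, bounded derivatives of all orders, and $\tau(F)\in C^\infty_\delta$. Then near infinity $F=\exp \xi$ for a vector field $\xi\in C^\infty_\delta$.
\end{lemma}

\pf Take $F'={\rm id}$ in \eqref{SY}. As $w$ is bounded, $\Delta w\ge cw-C\rho^\delta$ near infinity for some $c>0$. Compare $w$ with $A\rho^\delta+\epsilon\rho^{-a}$, where $A$ is large and $a>0$ satisfies $a(a+4)<c$. Letting $\epsilon\to0$ gives $w\le A\rho^\delta$. Schauder estimates give the derivatives. \qed

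\medskip
Call $g,g'\in\X_t$ {\it equivalent} if they are isometric by a diffeomorphism of bounded displacement. Lemma \ref{asy} applies to any such diffeomorphism. Let $\M$ be the set of pairs $(t,[g])$, $t\in[0,1]$. We say that $(t_i,[g_i])\to(t,[g])$ if $t_i\to t$ and, for suitable representatives $g_i$,
\begin{equation}\label{conv}
g_i-b_{t_i}\to g-b_t\quad\text{in }C^\infty_\delta .
\end{equation}
By Lemma \ref{asy}, this does not depend on the representative $g$.

\begin{lemma}\label{rig}
Suppose $g_i\to g$ and $g_i'\to g'$ as in \eqref{conv}, with the same $t_i$, and $\psi_i$ is an equivalence from $g_i$ to $g_i'$. Then $g$ and $g'$ are equivalent. If $g=g'$, then $\psi_i\to{\rm id}$ in $C^\infty_0$.
\end{lemma}

\pf The $\psi_i$ are uniformly bi-Lipschitz for the negatively curved metric $b_t$, and they fix its ideal boundary pointwise. Apply the Morse lemma to two orthogonal lines through a given point. This shows that the displacements are uniformly bounded, so a subsequence converges locally to an equivalence $\psi$.

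Suppose $g=g'$. By Lemma \ref{asy} the displacement of $\psi$ tends to $0$ at infinity. A geodesic tangent to a large sphere $\{r=\text{const}\}$ stays outside that sphere, where the curvature is negative. The displacement is convex along it and tends to $0$ at both ends, so it vanishes. Thus the isometry $\psi$ is the identity on an open set, hence everywhere.

If the convergence $\psi_i\to{\rm id}$ were not uniform, a limit based at points tending to infinity would be a non-trivial isometry of $H^5$ with bounded displacement. There is no such isometry. Convergence of derivatives follows since the $\psi_i$ are isometries. \qed

\section{A Volume Gap for Einstein 4-Manifolds.}

In this section $N$ is a closed connected oriented 4-manifold with $\Ric=3g$. We quote two results.

\smallskip
(A) (Gursky--LeBrun [17, Thm.~1].) If $W^+\not\equiv0$, then $\int|W^+|^2\ge6\vol N$.

(B) (Yan [26, Lemma 2.2].) Let $G$ be a smooth field of positive semi-definite symmetric $k\times k$ matrices on $N$, with $\int G$ positive definite. Then there is a positive definite symmetric solution $H$ of
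\begin{equation}\label{H}
\Delta H-\tfrac12(\nabla_iH)H^{-1}(\nabla_iH)-4H=-G .
\end{equation}
It is smooth by elliptic regularity.
\smallskip

The next estimate adapts Yan's scheme of integral identities to closed Einstein manifolds. For one harmonic form the sharp constant is due to Gursky [15].

\begin{proposition}\label{mult}
If $b^+(N)=k$, then $\int|W^+|^2\ge\frac32\left(\frac{17}{10}\right)^2k\vol N$.
\end{proposition}

\pf Let $\eta_1,\dots,\eta_k$ be a basis of the harmonic self-dual forms. Regard it as a bundle map $V:E\to\Lambda^+$, where $E=N\times\R^k$. Solve \eqref{H} with $G_{\alpha\beta}=\langle\eta_\alpha,\eta_\beta\rangle$, and use $H$ as the metric on $E$. Put
\[
\Phi=\tfrac12H^{-1}dH,\qquad D=d+\Phi,\qquad J=\tfrac12V^*V,\qquad S=VV^*,\qquad s=\tr S .
\]
Then $D$ is a metric connection, each $\Phi_i$ is self-adjoint, and $|S|^2=4\tr J^2$. Since $D-\Phi$ is flat, $B_{ij}=D_i\Phi_j$ is symmetric in $i,j$, and the curvature of $D$ is $\Omega_{ij}=-[\Phi_i,\Phi_j]$. Write $|\Omega|^2=\sum_{i<j}|\Omega_{ij}|^2$. Since $\tr(\Phi\wedge\Phi\wedge\Phi\wedge\Phi)=0$, we have $|\Omega|^2=2|\Omega^+|^2$. With $A=\Phi_i\Phi_i$, equation \eqref{H} reads
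\begin{equation}\label{J}
B_{ii}+A=2-J .
\end{equation}

\step1 For a symmetric 2-tensor $T$ with values in self-adjoint endomorphisms, let $\sigma(T)=\tr(T_{ii}T_{jj}-T_{ij}T_{ij})$. Then $\sigma(T)\le\frac34\tr(T_{ii}T_{jj})$. Take
\[
T_{ij}=\tfrac12\delta_{ij}-B_{ij}+C_{ij},\qquad C_{ij}=\tfrac12(\Phi_i\Phi_j+\Phi_j\Phi_i-A\delta_{ij}),
\]
so that $T_{ii}=J$. Expanding,
\[
\sigma(T)=3k-3\tr(B_{ii}+A)+\sigma(B)+\tr(B_{ii}A+2B_{ij}\Phi_i\Phi_j)+\sigma(C).
\]
Here $\tr B_{ii}$ is a divergence, and the cubic term is the divergence of $\tr(\Phi_iA)$. Directly, $\sigma(C)=\frac12|\Omega|^2$. The commutation formula $D_iD_j\Phi_i=D_jD_i\Phi_i+3\Phi_j+[\Omega_{ij},\Phi_i]$ gives $\int\sigma(B)=\int(3\tr A+2|\Omega|^2)$. Hence $\int\sigma(T)=3k\vol N+\frac52\int|\Omega|^2$. Since $\sigma(T)\le\frac3{16}|S|^2$,
\begin{equation}\label{IA}
\int|S|^2\ge16k\vol N+\frac{80}3\int|\Omega^+|^2 .
\end{equation}

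\step2 Put $U_i=V\Phi_i$. The derivative of $V$ for the flat connection on $E$ is $DV+U$. So the Weitzenb\"ock formula $\Delta\eta=4\eta-2W^+\eta$ becomes
\[
D_iD_iV+2(D_iV)\Phi_i+V(B_{ii}+A)=4V-2W^+V .
\]
Pair this with $V$ and integrate. Also integrate the divergence of $\langle U_i,V\rangle$. Using \eqref{J}, the two results are
\begin{align*}
2\int\langle W^+,S\rangle&=\int 2s+\tfrac12|S|^2+|DV|^2-2\langle DV,U\rangle,\\
0&=\int 2s-\tfrac12|S|^2-|U|^2+2\langle DV,U\rangle .
\end{align*}
Let $m=17/10$ and $n=m^2-m+1=219/100$. Subtracting $m-1$ times the second identity from the first gives
\begin{equation}\label{IB}
2\int\langle W^+,S\rangle=\int(4-2m)s+\tfrac m2|S|^2+|DV-mU|^2-n|U|^2 .
\end{equation}

Let $\Pi$ project $T^*N\otimes\Lambda^+$ onto the orthogonal complement of the kernel of the wedge product. Thus $|\Pi U|^2=\frac23|e^i\wedge U_i|^2$. The forms $\eta_\alpha$ are closed, so $\Pi(DV+U)=0$, and
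\[
|DV-mU|^2\ge(m+1)^2|\Pi U|^2\ge3n|\Pi U|^2 .
\]
Choose an orthonormal eigenbasis $\omega_a=I_a/\sqrt2$ of $S$, with eigenvalues $\lambda_a\ge0$, where the $I_a$ are anticommuting complex structures. The vectors $v_a=V^*\omega_a$ are orthogonal, with $|v_a|^2=\lambda_a$. Put $\Omega_c=\langle\Omega,\omega_c\rangle$, and let $\sum'$ denote the sum over cyclic permutations $(a,b,c)$ of $(1,2,3)$. Then
\[
3|\Pi U|^2=\sum_{a,b,i,j}\langle I_ae_i,I_be_j\rangle\langle\Phi_iv_a,\Phi_jv_b\rangle
=|U|^2+2\sqrt2\,{\sum}'\pm\langle\Omega_cv_a,v_b\rangle .
\]
Since $\Omega_c$ is skew, $|\langle\Omega_cv_a,v_b\rangle|\le|\Omega_c|\sqrt{\lambda_a\lambda_b/2}$. So \eqref{IB} yields
\begin{equation}\label{IC}
2\int\langle W^+,S\rangle\ge\int\tfrac m2|S|^2-2n{\sum}'|\Omega_c|\sqrt{\lambda_a\lambda_b}.
\end{equation}

\step3 The trace-free part $S_0$ of $S$ has $|S_0|^2=\frac23(|S|^2-\sum'\lambda_a\lambda_b)$. Expand $|W^+-\frac{3m}8S_0|^2\ge0$ and use \eqref{IC}:
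\[
\int|W^+|^2\ge\frac{3m^2}{32}\int|S|^2+{\sum}'\Big(\lambda_a\lambda_b-\frac{8n}m|\Omega_c|\sqrt{\lambda_a\lambda_b}\Big)
\ge\frac{3m^2}{32}\int|S|^2-\frac{16n^2}{m^2}|\Omega^+|^2 .
\]
Finally $(n/m)^2=(219/170)^2<5/3$, so \eqref{IA} gives the result. \qed

\begin{corollary}\label{gap}
$\theta_*\le300/389<25/32$. In particular \eqref{thr} implies \eqref{thr2}.
\end{corollary}

\pf Let $N$ have signature zero and not be the unit sphere. Put $k=b^+=b^-$ and $\theta=\vol N/\vol S^4$, so that $6\vol N=16\pi^2\theta$. As $b_1=0$, the Gauss--Bonnet and signature formulas give
\[
\int|W^+|^2=\int|W^-|^2=8\pi^2(k+1-\theta).
\]
This is positive, since otherwise $N$ would be the unit sphere. If $k\le1$, (A) gives $\theta\le(k+1)/3\le2/3$. If $k\ge2$, Proposition \ref{mult} gives $\theta\le(k+1)/(1+\frac{289}{200}k)\le300/389$. Lastly, $(10\sqrt3\,\pi)^2=384\pi^2\cdot\frac{25}{32}$. \qed

\section{Distance Functions at Infinity.}

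Let $g\in\X_t$ and $\gamma=\gamma_t$. Distances in this section refer to $g$. From now on a constant is called {\it uniform} if it is independent of $g$ and of $t\in[0,1]$.

\begin{lemma}\label{phi}
For $p\in B$, the function $q\mapsto e^{-d(p,q)}/\rho(q)$ extends continuously to $\bar B$, with positive boundary values $\varphi_p$. These have the following properties.

(i) $|\log\varphi_p-\log\varphi_{p'}|\le d(p,p')$.

(ii) $-\Delta_\gamma\varphi_p+\frac16R_\gamma\varphi_p\le8\varphi_p^3$ weakly.

(iii) The number $\theta(p)=\frac6{\pi^2}\int\varphi_p^4\,dv_\gamma$ satisfies $\theta_1\le\theta(p)\le1$, and $\theta(p)\ge Y[\gamma]^2/384\pi^2$. Every ball centered at $p$ has at least $\theta(p)$ times the volume of the hyperbolic ball of the same radius.

(iv) The height function $x(p)=1/\max\varphi_p$ is uniformly bounded above, $\log x$ is 1-Lipschitz, $x/\rho\to1$ at infinity, and $\Delta_gx\le-3x$ weakly. From every point there issues a unit speed ray along which $(\log x)'=-1$.
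\end{lemma}

\pf Near infinity $|\nabla r|=1+O(\rho^\delta)$ and $\nabla^2r=g-dr^2+O(\rho^2)$. Consider a minimizing geodesic from $p$, after its last crossing of a fixed large sphere $\{r=\text{const}\}$. Along it $u=r'$ starts non-negative and satisfies $u'=1-u^2+O(\rho^2)$. Hence $1-u=O(\rho)$. It follows that $\partial_r(d(p,\cdot)-r)=O(\rho)$ almost everywhere, so the boundary values are attained uniformly. Property (i) is the triangle inequality.

Let $w>0$ be smooth on $S^4$, with $\max\varphi_p/w=1$. Let $\rho_w$ be the geodesic defining function of $b_t$ for the boundary metric $w^2\gamma$. Since $\delta>2$, the hypersurface $\Sigma_\epsilon=\{\rho_w=\epsilon\}$ has outward mean curvature, with respect to $g$,
\begin{equation}\label{mc}
4+\tfrac16R_{w^2\gamma}\,\epsilon^2+o(\epsilon^2).
\end{equation}
Put $L_\epsilon=d(p,\Sigma_\epsilon)$. Then $e^{-L_\epsilon}/\epsilon\to1$, and the nearest points to $p$ on $\Sigma_\epsilon$ accumulate at maximum points of $\varphi_p/w$. At a nearest point, comparison bounds the mean curvature by $4\coth L_\epsilon=4+8\epsilon^2+o(\epsilon^2)$. Hence
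\begin{equation}\label{48}
R_{w^2\gamma}\le48\quad\text{at some maximum point of }\varphi_p/w .
\end{equation}
A test function touching $\varphi_p$ from above at a point can be modified, keeping its 2-jet there, so that it is positive and touches nowhere else. As $R_{w^2\gamma}=w^{-3}(-6\Delta w+R_\gamma w)$, the inequality (ii) holds in the viscosity sense. It therefore holds in distributions [20]. Being continuous with Laplacian bounded below, $\varphi_p$ lies in $H^1$.

Uniform convergence at the boundary gives
\begin{equation}\label{vol}
\lim_{L\to\infty}e^{-4L}\vol B_p(L)=\tfrac14\int\varphi_p^4 .
\end{equation}
In $H^5$ this limit is $\pi^2/24$. So Bishop--Gromov gives $\theta(p)\le1$ and the volume bound. Testing (ii) with $\varphi_p$ gives $Y[\gamma]\le48\|\varphi_p\|_4^2$, that is, $\theta(p)\ge Y[\gamma]^2/384\pi^2$. With \eqref{th1} this proves (iii).

Taking $w$ constant in \eqref{48} gives $x^2\le48/\min R_\gamma$. If $d_\epsilon$ is the distance to $\{\rho=\epsilon\}$, then $x=\lim\epsilon e^{d_\epsilon}$ locally uniformly. This gives the Lipschitz bound, the limit of $x/\rho$, and the rays. Since $R_\gamma>0$, \eqref{mc} and Riccati comparison give $\Delta d_\epsilon\le-4$ weakly for small $\epsilon$. Hence $\Delta x\le-3x$. \qed

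\begin{proposition}\label{curv}
The curvature of $g$ and all its derivatives are uniformly bounded, and the injectivity radius is uniformly bounded below.
\end{proposition}

\pf By Lemma \ref{phi}(iii) and the ellipticity of the Einstein equation, it suffices to bound the curvature. If this fails, rescaling at points of almost maximal curvature gives a smooth limit $Z$. It is complete, Ricci-flat and not flat, and its asymptotic volume ratio is some $\theta\ge\theta_1$. Its compact subsets embed in $B$.

We use the following facts on non-collapsed limits of Ricci-flat manifolds [8], [9]. Tangent cones are metric cones, volume is continuous, the convergence is smooth on the regular set, and the singular set has codimension at least four.

Let $C(N)$ be a tangent cone at infinity of $Z$. Its volume density is at least $\theta$ at every point. A tangent cone at a point other than the vertex has the form $\R\times C(N')$. A singular point of $N'$ would produce a singular set of dimension two, so $N'$ is a smooth Einstein 3-manifold, that is, $N'=S^3/\Gamma$. Since $1/|\Gamma|\ge\theta>1/2$, the group $\Gamma$ is trivial.

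Thus $N$ is a smooth closed 4-manifold with $\Ric=3g$ and $\vol N=\theta\vol S^4$. By smooth convergence it embeds in $B=\R^5$. It therefore bounds a compact domain, so it is orientable and has signature zero. As $\theta>\theta_*$, $N$ is the unit sphere. Then $\theta=1$ and $Z$ is flat, a contradiction. \qed

\medskip
Let $\pi(p)\in S^4$ be a maximum point of $\varphi_p$, chosen as a Borel function of $p$. Along a minimizing geodesic from $p$ to a point tending to $\pi(p)$, the height after time $s$ is at most $(1+o(1))x(p)e^{-s}$. Integrating the length element of $\rho^2g$ gives
\begin{equation}\label{qual}
d_{\rho^2g}(p,\pi(p))\le C_g\,x(p),
\end{equation}
with a constant depending on $g$. The next result says that the pair $(x,\pi)$ is nearly an isometry in a uniform sense. We write points of the upper half-space $H^5$ as $(\zeta,\eta)\in\R^+\times\R^4$.

\begin{proposition}\label{blow}
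Let $g_i\in\X_{t_i}$, and let $p_i\in B$ have heights $z_i\to0$. On $S^4$ use $\gamma_{t_i}$-normal coordinates at $\pi(p_i)$, dilated by $1/z_i$. Then a subsequence of $(B,g_i,p_i)$ converges smoothly to a space $Z$, and there is an isometry $\iota:Z\to H^5$ such that
\[
(x(q_i)/z_i,\ \pi(q_i))\to\iota(q)\quad\text{whenever }q_i\to q .
\]
\end{proposition}

\pf A smooth limit $Z$ exists by Proposition \ref{curv}. Let $q_i\to q$, and let $\psi_i$ be $z_i\varphi_{q_i}$ in the dilated coordinates. The $\psi_i$ are bounded, and their Laplacians are bounded below. So they are bounded in $H^1_{loc}$, and a subsequence converges in $L^4_{loc}(\R^4)$ to a function $\psi$ with
\[
-\Delta\psi\le8\psi^3,\qquad\int\psi^4\le\pi^2/6 .
\]
If $q_i=p_i$, then $\psi_i(0)=1$, and the mean value inequality shows that $\psi\not\equiv0$. The same follows for all $q_i$ by Lemma \ref{phi}(i).

Test the inequality with $\psi$ times the square of a standard cutoff. The error tends to zero because $\psi\in L^4$. With the sharp Sobolev inequality, we get
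\[
\frac{8\pi}{\sqrt6}\|\psi\|_4^2\le\int|\nabla\psi|^2\le8\|\psi\|_4^4 .
\]
This forces $\int\psi^4=\pi^2/6$ and equality throughout. By the Aubin--Talenti classification of extremals,
\[
\psi(y)=\beta_{\zeta,\eta}(y)=\frac{\zeta}{\zeta^2+|y-\eta|^2}
\]
for some $(\zeta,\eta)\in H^5$. In particular $\theta(q_i)\to1$, so $Z$ is isometric to $H^5$ by Lemma \ref{phi}(iii). Also, no $L^4$ mass of $\varphi_{q_i}$ escapes to infinity in the dilated coordinates.

By the mean value inequality, a definite amount of mass lies near $\pi(q_i)$. So $\pi(q_i)$ stays bounded, and at any limit point $\eta'$ we have $\psi(\eta')\ge\limsup\max\psi_i$ along the corresponding subsequence. On the other hand $\liminf\max\psi_i\ge\max\psi$. Hence $(x(q_i)/z_i,\pi(q_i))\to(\zeta,\eta)$. We call this point $\iota(q)$.

The functions $\log\beta$ are Busemann functions, so $\sup\log(\beta_a/\beta_{a'})=d_{H^5}(a,a')$. By Lemma \ref{phi}(i) and a diagonal argument, one subsequence serves for all $q$, and $\iota$ is 1-Lipschitz.

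It remains to show that $\iota$ does not decrease distances. Let $q_i\to q$ and $q_i'\to q'$, put $\ell=d(q,q')$, and fix $\epsilon>0$. The unit vectors $v$ at $q_i$ with $d(\exp(\ell v),q_i')<\epsilon$ form a fraction at least $\sigma>0$ of the unit sphere, for large $i$. Let $v(L)$ be the volume of the hyperbolic annulus with radii $L-\epsilon$ and $L$.

By \eqref{vol}, the annulus with these radii about $q_i$ has volume $(\theta(q_i)+o(1))v(L)$ as $L\to\infty$. By Bishop's inequality, minimizing geodesics in the remaining directions cover at most $(1-\sigma)v(L)$ of it. Therefore
\[
\vol\big(B_{q_i'}(L-\ell+\epsilon)\setminus B_{q_i}(L-\epsilon)\big)\ge(\theta(q_i)-1+\sigma+o(1))\,v(L).
\]
Divide by $e^{4L}$ and let $L\to\infty$, as in \eqref{vol}. Then let $i\to\infty$. Since no mass escapes,
\[
\int\big(e^{-4(\ell-\epsilon)}\beta_{\iota(q')}^4-e^{-4\epsilon}\beta_{\iota(q)}^4\big)_+>0 .
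\]
So $d(\iota(q),\iota(q'))\ge\ell-2\epsilon$. Thus $\iota$ is an isometric embedding between two copies of $H^5$, and hence an isometry. \qed

\section{Compactness.}

\begin{theorem}\label{cpt}
Every sequence in $\M$ has a convergent subsequence.
\end{theorem}

\pf We put each $g\in\X_t$ in harmonic gauge on a collar of uniform size, and estimate it there. Write $b=b_t$. By a {\it blow-up} we mean a limit as in Proposition \ref{blow}. In the coordinates $\rho/z_i$ and the dilated coordinates on $S^4$, the metrics $b_{t_i}$ converge smoothly to the half-space metric.

\step1 {\it An approximate isometry.} Fix a smooth radial bump function supported within the uniform injectivity radius. Average $x$ and $\pi\in S^4\subset\R^5$ against it, obtaining smooth functions $\hat x$ and $\hat\pi$. In $H^5$ this averaging fixes $\eta$ and multiplies $\zeta$ by a constant. We divide $\hat x$ by that constant.

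By Proposition \ref{blow}, there is a uniform $x_0>0$ such that $\hat\pi\ne0$ where $\hat x\le x_0$. There, let $\Psi(p)$ be the point with $\rho=\hat x(p)$ and $y=\hat\pi(p)/|\hat\pi(p)|$. Extend $\Psi$ to a map $B\to B=\R^5$ by multiplying it by a cutoff function of $\hat x$, equal to $1$ for $\hat x\le x_0/2$ and to $0$ for $\hat x\ge x_0$.

Derivatives of the averages fall on the bump function. So in every blow-up $\Psi$ converges smoothly to $\iota$. Consequently, with uniform constants, $\Psi:(B,g)\to(B,b)$ has bounded derivatives and $\rho\circ\Psi$ is comparable to $x$. Moreover there is a uniform $x_1>0$ such that, on $\{x<x_1\}$, we have $|\tau(\Psi)|\le1$ and the singular values of $d\Psi$ are at least $9/10$. By \eqref{qual}, $\Psi$ has bounded displacement, though we have no uniform bound for it.

\step2 {\it A harmonic map.} On each domain of a smooth exhaustion of $B$, solve the Dirichlet problem for harmonic maps into $(B,b)$ with boundary values $\Psi$, cf.~[19]. Let $w$ be the distance from the solution to $\Psi$. By \eqref{SY}, $(w-1)_+$ is subharmonic on $\{x<x_1\}$, and $\Delta(w-1)_+\ge-C$ everywhere. Since $\Delta x\le-3x$, the maximum principle gives $(w-1)_+\le Cx/x_1$. This is uniformly bounded.

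By Cheng's gradient estimate [10] and elliptic regularity, the solutions subconverge to a harmonic map $F:(B,g)\to(B,b)$. Its distance to $\Psi$ and all its derivatives are uniformly bounded.

In a blow-up, $F$ subconverges to a harmonic map whose distance $w$ to $\iota$ is bounded and satisfies $\Delta w\ge\min(w,1)$. By the maximum principle at infinity, $w=0$. Hence for every $\epsilon>0$ there is a uniform $\rho_1>0$ such that
\begin{equation}\label{small}
\|F^*b-g\|_{C^3}\le\epsilon\quad\text{on }F^{-1}\{\rho<\rho_1\}.
\end{equation}
The map $F$ is proper, so over $\{\rho<\rho_1\}$ it is a covering. By Lemma \ref{asy}, it has just one sheet near infinity. So it is a diffeomorphism there.

\step3 {\it Uniform decay.} On $\{\rho<\rho_1\}$, put $G=(F^{-1})^*g=b+h$. Then $\|h\|_{C^3}\le C\epsilon$. Lemma \ref{asy} gives $h\in C^\infty_\delta$, but with no uniform bound. The identity map from $G$ to $b$ is harmonic, so the Einstein equation takes the DeTurck form. With $\nabla$ the connection of $b$ and $\mathcal L=G^{ij}\nabla_i\nabla_j$, and using \eqref{err},
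\begin{equation}\label{DT}
\mathcal Lh+2\mathring R h=O(\rho^4+|h|^2+|\nabla h|^2).
\end{equation}
Here $\mathring Rh=h-(\tr h)b+O(\rho^2|h|)$ is the curvature action of $b$. Interior estimates bound $|\nabla h|(p)$ by $C(\sup_{B_p(1)}|h|+\rho^4(p))$.

For $s>0$ let $\omega=\rho^3+s\rho^2$. If $\epsilon$ and $\rho_1$ are small, then $\mathcal L\omega\le-\frac52\omega$. Since $\delta>2$, the function $|h|/\omega$ attains its maximum $K$ on $\{\rho\le e^{-2}\rho_1\}$. If it does so at a point with $\rho\ge e^{-4}\rho_1$, then $K$ is uniformly bounded. Otherwise, assuming $K>0$, at the maximum point \eqref{DT} gives
\[
-\tfrac52K\omega\ \ge\ \mathcal L|h|\ \ge\ -\tfrac94K\omega-C\epsilon K\omega-C\rho^4 .
\]
Fix $\epsilon$ with $C\epsilon<1/8$. Then $K$ is uniformly bounded in this case too, independently of $s$. Letting $s\to0$ gives $|h|\le C\rho^3$. By Schauder estimates, $h$ is uniformly bounded in $C^{k,\alpha}_3$ for every $k$ on a uniform collar $O=\{\rho\le\rho_2\}$.

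\step4 {\it The interior.} The function $x$ is uniformly bounded above and below on $B\setminus F^{-1}(O)$. The rays of Lemma \ref{phi}(iv) therefore join each point of this set to $F^{-1}(\partial O)$ within a uniformly bounded distance. That hypersurface is connected and has bounded diameter. So $B\setminus F^{-1}(O)$ has uniformly bounded diameter.

Now take a sequence $g_i\in\X_{t_i}$, with harmonic maps $F_i$. Apply Proposition \ref{curv} and the Cheeger--Gromov theorem. After passing to a subsequence and shrinking $O$, we obtain a manifold $X$, the union of $O$ and a compact set, and diffeomorphisms $f_i:X\to B$. These equal $F_i^{-1}$ on $O$, and $f_i^*g_i$ converges smoothly on compact sets.

By Lemma \ref{asy}, $f_1=\exp\xi$ near infinity, with $\xi\in C^\infty_\delta$. Cutting off $\xi$ far out gives a diffeomorphism $X\to B$ which is the identity near infinity. We use it to identify $X$ with $B$. Then $f_i^*g_i\in\X_{t_i}$ is equivalent to $g_i$. The tensors $f_i^*g_i-b_{t_i}$ converge locally and are bounded in $C^\infty_3$. Since $\delta<3$, they converge in $C^\infty_\delta$. \qed

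\section{Existence.}

Call $g\in\X_t$ {\it non-degenerate} if every solution in $C^\infty_\delta$ of the linearized Einstein equation has the form $L_\xi g$ with $\xi\in C^\infty_\delta$. This depends only on the class $[g]$. We use the following linear theory [14], [21, Thm.~C and Props.~D, E]. The operator $\nabla^*\nabla-2\mathring R$ on symmetric 2-tensors is Fredholm of index zero from $C^{2,\alpha}_\delta$ to $C^{0,\alpha}_\delta$, and it is invertible on $H^5$. The operator $\nabla^*\nabla+4$ on vector fields is invertible at the weights $0$ and $\delta$.

\begin{lemma}\label{chart}
Each point $(t_0,[g])$ of $\M$ has a neighborhood homeomorphic to the part with $t\in[0,1]$ of the zero set of a real-analytic germ
\[
f:(\R\times\R^d,(t_0,0))\to(\R^d,0).
\]
The homeomorphism preserves $t$, and a zero $(t,u)$ is non-degenerate exactly when $\det\partial_uf\ne0$.
\end{lemma}

\pf Put $g_t=g+b_t-b_{t_0}$. For $G=g_t+h$, let $\nu$ be the tension field of ${\rm id}:(B,G)\to(B,g_t)$, with the sign $\nu^k=G^{ij}(\Gamma(G)-\Gamma(g_t))^k_{ij}$. Define
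\[
\mathcal E(t,h)=\Ric_G+4G-\tfrac12L_\nu G .
\]
By \eqref{err} and the analyticity of $b_t$ in $t$, this is a real-analytic map from a neighborhood of $(t_0,0)$ in $\R\times C^{2,\alpha}_\delta$ to $C^{0,\alpha}_\delta$. Its $h$-derivative at $(t_0,0)$ is $\frac12(\nabla^*\nabla-2\mathring R)$. Lyapunov--Schmidt reduction identifies its zero set $\mathcal Z$ with that of a germ $f$ as stated. On $\mathcal Z$ the $C^{2,\alpha}_\delta$ and $C^\infty_\delta$ topologies agree, by elliptic regularity.

At a small zero, the Bianchi identity gives $\nabla^*\nabla\nu-\Ric_G(\nu)=0$. Since $\Ric_G<0$ and $\nu$ decays, $\nu=0$. So $G\in\X_t$, and $\mathcal Z$ maps continuously to $\M$.

Conversely, apply the implicit function theorem to the harmonic map equation for $\exp\xi:(B,G)\to(B,g_t)$. Its linearization in $\xi$ is close to $-(\nabla^*\nabla+4)$. So for $G-g_t$ small in $C^{k,\alpha}_\delta$, $k$ large, there is a small solution $\xi$ of weight $\delta$. It depends continuously on $(t,G)$, and it is unique among solutions small in $C^{2,\alpha}_0$. Pushing an Einstein metric $G$ forward by $\exp\xi$ gives a point of $\mathcal Z$. Hence any sequence in $\M$ which converges to the image of a point of $\mathcal Z$ eventually lifts to a sequence converging to that point.

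The map $\mathcal Z\to\M$ is injective near $(t_0,0)$. If not, there are distinct equivalent zeros $(t_i,h_i)$ and $(t_i,h_i')$ tending to $(t_0,0)$. By Lemma \ref{rig} the equivalences tend to the identity in $C^\infty_0$. They are harmonic from $g_{t_i}+h_i$ to $g_{t_i}$, as is the identity. By uniqueness they equal the identity, a contradiction.

Finally, linearize the same two arguments at a zero. The Bianchi identity shows that $\ker D_h\mathcal E$ consists of the infinitesimal Einstein deformations in the linearized gauge. Every infinitesimal Einstein deformation is brought to this gauge by a unique $L_\xi G$. So $D_h\mathcal E$ is invertible exactly when $G$ is non-degenerate. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}:} By Corollary \ref{gap}, it suffices to treat a path satisfying \eqref{thr2}, as in \S1. The space $\M$ is sequentially compact by Theorem \ref{cpt}. Limits are unique by Lemma \ref{rig}, so by Lemma \ref{chart} it is Hausdorff.

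We first determine the fiber over $t=0$. For $g\in\X_0$, Lemma \ref{phi}(iii) gives $\theta\equiv1$. So there is an isometry $(B,g)\to(B,b_0)$. Viewed as a self-map of $(B,b_0)$, it is bi-Lipschitz with distortion tending to $1$ at infinity. Its boundary map is then 1-quasiconformal, hence M\"obius. After composition with a hyperbolic isometry, it fixes the boundary and so has bounded displacement. Thus the fiber is the single non-degenerate point $(0,[b_0])$.

Let $\mathcal G$ be the closure in $\M$ of the non-degenerate points. Near a non-degenerate point, $t$ is a coordinate on $\M$. At any other point of $\mathcal G$, complexify the germ $f$ of Lemma \ref{chart}. The irreducible components of $\{f=0\}$ not contained in $\{\det\partial_uf=0\}$ are finitely many complex curves. On each of them, $t$ is non-constant and the determinant is non-zero away from the base point. A curve which is not invariant under conjugation has no other real points nearby. On an invariant curve, the Puiseux parametrization shows that the real points form two half-arcs.

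So $\mathcal G$ is locally a finite union of half-arcs with a common endpoint, and their number is even when $0<t<1$. Take as vertices the degenerate points of $\mathcal G$ and its points over $t=0,1$. These form a closed discrete set, which is finite by compactness. The rest of $\mathcal G$ consists of finitely many open arcs, on each of which $t$ is monotone. Hence $\mathcal G$ is a finite graph.

The vertex $(0,[b_0])$ has valence one. A finite graph has an even number of vertices of odd valence, so there is another, and it must lie over $t=1$. Thus $\X_1\ne\emptyset$. \qed

\medskip
The metrics obtained have $C^{2,1/2}$ compactifications with smooth boundary metric. By [11] they are polyhomogeneous in suitable collar coordinates.

\medskip
\noindent{\bf Proof of Corollary \ref{cor}:} (i) The Gauss--Bonnet formula for a Yamabe minimizer on $S^4$ gives
\[
Y^2/24\ge16\pi^2-\int|W|^2 .
\]
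So $Y^2>300\pi^2$ along the path. Since $Y$ is continuous and starts positive, \eqref{thr} holds.

(ii) Parametrize the hypersurface by its Gauss map. Let $r_1\le\dots\le r_4$ be the principal radii, and put $s_{ij}=|r_i-r_j|/\sqrt{r_ir_j}$. The Gauss equation gives
\[
\int|W|^2=\frac16\int_{S^4}(s_{12}s_{34})^2+(s_{13}s_{24})^2+(s_{14}s_{23})^2 .
\]
On the outer parallel hypersurface at distance $a$, each $r_i$ is replaced by $r_i+a$. So each $s_{ij}$ is non-increasing in $a$. After rescaling, these hypersurfaces converge smoothly to the round sphere as $a\to\infty$. Thus (i) applies.

Suppose now that $r_4\le\mu r_1$. Then $s_{ij}^2\le(\mu-1)^2/\mu$. Since $s_{13}s_{24}=s_{12}s_{34}+s_{14}s_{23}$, the integrand is at most $2(s_{13}s_{24})^2$. Hence
\[
\int|W|^2\le\frac{8\pi^2}9\,\frac{(\mu-1)^4}{\mu^2},
\]
which is less than $\frac72\pi^2$ for $\mu=3.7$. On an ellipsoid, $\mu$ may be taken to be the square of the axis ratio. \qed

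\medskip
We do not know whether the set of classes satisfying \eqref{thr} is connected. If it is, the path can be dropped from the statement of Theorem \ref{main}.

\end{document}
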